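\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{LM}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem*{conj}{Conjecture}

\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\bs}{\backslash}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\htt}{\operatorname{ht}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\title{\textbf{Orthogonal periods of minimal parabolic Eisenstein series}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be the special orthogonal group of an anisotropic quadratic form in $n$ variables over a number field, and let $E$ be an Eisenstein series on $GL(n)$ induced from a character of the Borel subgroup. We show that the period of $E$ over $H$ is, up to a product of Hecke $L$-functions, an explicit finite sum of products of two quadratic Weyl group multiple Dirichlet series of type $A_{n-1}$. This is the identity predicted for these series by Jacquet's conjecture relating orthogonal periods to the double cover of $GL(n)$. We prove it for every $n$, and more generally for every split simply laced group.
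\end{abstract}

\section*{Introduction}

Let $k$ be a number field with ring of ad\`eles $\A$, and let $H\subset GL(n)$ be the special orthogonal group of an anisotropic quadratic form. We consider the period $\int_{H(k)\bs H(\A)}E(h)\,dh$ of an Eisenstein series $E$ induced from the Borel subgroup. For a positive definite form over $\mathbb{Q}$, it counts flags of sublattices by their determinants, on average over a genus. In general it is not an Euler product. Our purpose is to compute it. The answer has the shape
\[
\int_{H(k)\bs H(\A)}E(h)\,dh\;=\;W\cdot\sum_{\xi,\xi'}C(\xi,\xi')\,Z_\xi\,Z_{\xi'} .
\]
Here the sum is finite, the $Z_\xi$ are the quadratic Weyl group multiple Dirichlet series of Chinta and Gunnells \cite{CG}, $W$ is the inverse of a product of Hecke $L$-functions, and the $C(\xi,\xi')$ are explicit local integrals at the bad places.

For $n=2$ this is the factorization of the zeta function of a quadratic field. For $n=3$, $k=\mathbb{Q}$ and the sum of three squares, a formula of this shape was proved by Chinta and Offen \cite{CO1}. That is the closest earlier work, and as far as we know no case with $n\geq 4$ has been treated. The relative trace formula proposed by Jacquet \cite{J} should lead to such identities. Its fundamental lemma for unit elements is studied in \cite{Mao} and \cite{Do}, but we do not use it. For unitary groups, where the answer is a sum of Euler products, see \cite{LR}, \cite{O} and \cite{FLO}.

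The local integrals which occur are the spherical functions on symmetric matrices of Hironaka \cite{Hi}, who studied their functional equations by reduction to binary forms. They lie outside the scope of the general formula of \cite{Sak}. We show that at the base point they factor as products of two Chinta--Gunnells functions.

Our argument resembles in outline the one that Matringe \cite{Ma} applied to a Galois period, and as there we use Bernstein's theorem for rationality (Proposition \ref{rat}). An invariant form on an induced representation is written as an integral over an open orbit, regarded as a rational function of the inducing parameters, and then identified with an expression made from Whittaker functions. (See \cite{MOY} for recent global uses of open orbit integrals.) In our case there are many open orbits, and the Whittaker functions are metaplectic. The identification comes from functional equations, together with a lowest term argument which is familiar in the theory of multiple Dirichlet series (see \cite{CFG}). The new point is a rule, depending on a two-colouring of the Dynkin diagram, which combines two Chinta--Gunnells functions into a solution of Hironaka's equations. Quadratic reciprocity then separates the two factors globally. Only the Dynkin diagram matters, so the result also holds in types $D$ and $E$.

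Section 1 fixes notations and describes the open orbits. Section 2 defines the local forms and continues them by Bernstein's theorem. Section 3 computes them at the good places (Theorem \ref{local}). Section 4 proves the global formula (Theorem \ref{global}). A calculation with binary forms is left to the appendix.

The conjecture behind this work can be put informally as follows (see \cite{J}, \cite{CO1}).

\begin{conj}
The product of an orthogonal period of an automorphic form on $GL(n)$ with its Whittaker coefficient is, up to local factors at finitely many places, a finite sum of products of two Whittaker coefficients of the corresponding forms on the double cover of $GL(n)$.
\end{conj}

In our formula, $W$ is the unramified part of the Whittaker coefficient of $E$. The series $WZ_\xi$ are, after a standard change of normalization, those occurring in the Whittaker coefficients of the Borel Eisenstein series on the double cover (\cite{BBF}, \cite{CO2}, \cite{Mc}). So Theorem \ref{global} establishes the conjecture for Borel Eisenstein series and anisotropic forms. For isotropic forms it computes the contribution of the open orbits. We prove nothing about cusp forms.

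\section{Notations}

Let $k$ be a field of characteristic zero. Let $G$ be a split, simply connected, almost simple group over $k$, with simply laced root system of rank $r$. We fix a Borel subgroup $B=TN$ with opposite $T\bar N$. The simple roots $\alpha_i$, the fundamental weights $\omega_i$ and the Chevalley generators $X_i,Y_i$ are indexed by $I=\{1,\dots,r\}$. We identify $T$ with $\mathbb{G}_m^r$ by $t\mapsto(t_i)=(\omega_i(t))$, and we view characters of $T$ as characters of $B$. We write $j\sim i$ for adjacency in the Dynkin diagram, so that
\[
2\omega_i-\alpha_i=\sum_{j\sim i}\omega_j .
\]
The diagram is a tree. We fix a partition $I=I_1\sqcup I_2$ such that adjacent vertices lie in different parts. By an \emph{edge} $(i,l)$ we always mean a pair with $i\in I_1$, $l\in I_2$ and $i\sim l$.

Fix $\delta_1,\dots,\delta_r$ in $k^*$. Let $\theta$ be the involution of $G$ which inverts $T$ and satisfies $\theta(Y_i)=\delta_iX_i$, and let $H=G^\theta$. Over $\bar k$ the group $H$ is
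\[
SO_{r+1},\quad (Spin_r\times Spin_r)/\mu_2,\quad Sp_8/\mu_2,\quad SL_8/\mu_2,\quad Spin_{16}/\mu_2
\]
in types $A_r$, $D_r$, $E_6$, $E_7$, $E_8$ respectively. For $G=SL(n)$ and $\delta_i=-a_{i+1}/a_i$, it is the special orthogonal group of the form $\langle a_1,\dots,a_n\rangle$. A Borel Eisenstein series on $GL(n)$ restricts to one on $SL(n)$, so this covers the situation of the introduction.

Let $V_i$ be the irreducible representation with highest weight $\omega_i$ and highest weight vector $v_i$. Its twist by $\theta$ is its dual. Hence there is a unique bilinear form $\beta_i$ on $V_i$ with $\beta_i(gv,\theta(g)w)=\beta_i(v,w)$ and $\beta_i(v_i,v_i)=1$. It is symmetric, and distinct weight spaces are orthogonal for it. We put $Q_i(v)=\beta_i(v,v)$ and
\[
d_i(g)=Q_i(g^{-1}v_i),\qquad d=(d_1,\dots,d_r),\qquad \tau(g)=\theta(g)g^{-1}.
\]
Then $d_i(bgh)=\omega_i(b)^{-2}d_i(g)$ for $b\in B$ and $h\in H$. We denote by $G^\circ$ the open set where no $d_i$ vanishes, and regard $d$ as a map from $G^\circ$ to $T$. For $SL(n)$ the $d_i(g)$ are, up to constants, the leading minors of the transform of the quadratic form by $g^{-1}$.

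\begin{LM}\label{orbits}
Let $F$ be an extension of $k$.
\begin{enumerate}
\item Let $c\in T(F)$. There is $g\in G(F)$ with $d(g)=c$ if and only if there is $g_c\in G(F)$ with $\tau(g_c)=c$, and these $g$ then form the set $N(F)g_cH(F)$. The stabilizer of $Bg_c$ in $H$ is $g_c^{-1}T[2]g_c$, which has $2^r$ points, all rational. In particular $d$ embeds $B(F)\bs G^\circ(F)/H(F)$ in $T(F)/T(F)^2$, and $G^\circ=BH$ over $\bar F$.
\item If $g\in G(F)$ is not in $G^\circ$, then $g^{-1}Bg\cap H$ contains a nontrivial $F$-split torus.
\end{enumerate}
\end{LM}

\begin{proof}
We have $d_i(g)=\beta_i(v_i,\tau(g)v_i)$, so the $d_i(g)$ are the generalized principal minors of $\tau(g)$. Thus $g\in G^\circ$ if and only if $\tau(g)\in\bar NTN$, and then $\tau(g)=\bar n\,d(g)\,n$. Since $\theta(\tau(g))=\tau(g)^{-1}$, uniqueness of this decomposition gives $\bar n=\theta(n)^{-1}$, that is, $\tau(ng)=d(g)$. The fibres of $\tau$ are the cosets $gH$. For $b\in B$, the equation $\tau(bg_c)=c$ reads $\theta(b)cb^{-1}=c$, which means $b\in T[2]$. As $d(tg)=t^{-2}d(g)$ for $t\in T$, the first assertion follows.

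The Borel subgroup $B'=g^{-1}Bg$ contains a $\theta$-stable maximal torus defined over $F$ (\cite{HW}), and this torus is split. If $\theta$ inverts it, then $\theta(B')$ is opposite to $B'$, which means $\tau(g)\in\bar NTN$. Otherwise $\theta$ fixes a nontrivial subtorus.
\end{proof}

Let $G_i\simeq SL(2)$ be the subgroup attached to $\alpha_i$. The plane $W_i\subset V_i$ with basis $(v_i,Y_iv_i)$ is stable under $B$, and it is the standard representation of $G_i$. For $g\in G$, let $y_{i,g}$ be the binary form $w\mapsto Q_i(g^{-1}w)$ on $W_i$. By the discriminant of a binary form we mean minus the determinant of its Gram matrix.

\begin{LM}\label{rankone}
For $a\in G_i$ one has $d_i(ag)=y_{i,g}(a^{-1}v_i)$, and $d_j(ag)=d_j(g)$ for $j\neq i$. The discriminant of $y_{i,g}$ is $\delta_i\prod_{j\sim i}d_j(g)$.
\end{LM}

\begin{proof}
The first assertions hold because $G_i$ fixes $v_j$ for $j\ne i$. As a function of $g$, the discriminant is right $H$-invariant, and it transforms on the left under $B$ by $-2(2\omega_i-\alpha_i)$. The same is true of $\prod_{j\sim i}d_j$. Since $BH$ is dense, the two functions are proportional. At $g=1$ the Gram matrix is $\mathrm{diag}(1,-\delta_i)$.
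\end{proof}

\section{Analytic continuation of open orbit forms}

In this section $F$ is a local field containing $k$, and $K$ is the usual maximal compact subgroup of $G(F)$. For a character $\chi=(\chi_1,\dots,\chi_r)$ of $T(F)$, we write $|\chi_i|=|\cdot|^{\mathrm{Re}\,\chi_i}$. We also write $|c|=\prod_i|c_i|$ for $c\in T(F)$. Let $I(\chi)$ be the space of smooth functions on $G(F)$ such that $f(bg)=\chi(b)^2f(g)$.

Fix a Haar measure on $H(F)$. For $f\in I(\chi)$ and $c\in T(F)$ we set
\[
J(f,c)=\chi(c)\int_{H(F)}f(g_ch)\,dh
\]
if $g_c$ exists, and $J(f,c)=0$ otherwise. This is an $H(F)$-invariant form in $f$, and it depends only on $c$ modulo $T(F)^2$.

\begin{LM}\label{measure}
There is a constant $C_0>0$, independent of $c$, such that $h\mapsto Bg_ch$ carries $dh$ to the restriction of $C_0|d(\kappa)|^{-1}d\kappa$ to the orbit of $Bg_c$. Here $d\kappa$ is the $K$-invariant measure on $B(F)\bs G(F)$. Hence
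\[
J(f,c)=C_0\int_{\{\kappa\in K,\ d(\kappa)\in cT(F)^2\}}f(\kappa)\,\chi(d(\kappa))\,|d(\kappa)|^{-1}d\kappa ,
\]
and the integral converges absolutely when all $\mathrm{Re}\,\chi_i\geq1$.
\end{LM}

\begin{proof}
The function $\prod_id_i^{-1}$ transforms under $B$ by the sum of the positive roots. It therefore defines an $H$-invariant algebraic volume form on $B\bs G^\circ$, whose measure is a multiple of $|d(\kappa)|^{-1}d\kappa$. Its pullback by $h\mapsto Bg_ch$ is an invariant volume form on $H$. This pullback is independent of $c$, because $g_c\in Bh_0$ for some $h_0\in H(\bar F)$, and invariant volume forms on the connected reductive group $H$ are bi-invariant. The map is $2^r$ to one on $H(F)$. The formula follows, as $g\mapsto f(g)\chi(d(g))$ is left $B(F)$-invariant.
\end{proof}

Suppose now that $F$ is $p$-adic, with residue field of order $q$. For $s\in\mathbb{C}^r$ put $\chi_s=(\chi_i|\cdot|^{s_i})$, and let $f_s\in I(\chi_s)$ agree with $f\in I(\chi)$ on $K$. Bernstein's theorem (\cite{Ba}, see also Theorem 2.1 of \cite{Ma}) concerns a system of linear equations for a linear form on a space of countable dimension, with coefficients polynomial in the $q^{\pm s_i}$. It says that if the solution exists and is unique for $s$ in a non-empty open set, then it is a rational function of the $q^{-s_i}$. The next statement is a case of the results of \cite{BD}; we give the short argument.

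\begin{prop}\label{rat}
The function $s\mapsto J(f_s,c)$ is rational in $q^{-s_1},\dots,q^{-s_r}$.
\end{prop}

\begin{proof}
Consider the equations saying that a form on $I(\chi_s)$ is $H(F)$-invariant, and agrees with $J(\cdot,c)$ on the functions supported in $G^\circ(F)$. They are polynomial by Lemma \ref{measure}, and $J(\cdot,c)$ is a solution when the real parts are large.

The difference of two solutions is supported on the other $H(F)$-orbits in $B(F)\bs G(F)$, which are finite in number (\cite{HW}). By Frobenius reciprocity, such an orbit carries an invariant form only if $\chi_s^2$ restricts to a prescribed character of its stabilizer. This stabilizer contains a nontrivial split torus by Lemma \ref{orbits}, so the condition confines $s$ to a hypersurface. Bernstein's theorem therefore applies.
\end{proof}

\section{The open orbit forms for unramified data}

Let $F$ be $p$-adic, with ring of integers $\OO$, uniformizer $\varpi$, valuation $v$ and \emph{odd} residual cardinality $q$. We assume that the $\delta_i$ are units. Then $\theta$ preserves $K=G(\OO)$. The form $\beta_i$ is integral on the $K$-stable lattice generated from $v_i$ by the divided powers of the $Y_j$. So for $\kappa\in K$, the $d_i(\kappa)$ and the forms $y_{i,\kappa}$ are integral.

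Let $\eta$ be the nontrivial quadratic character of $\OO^*$, and let $\Gamma=(\OO-\{0\})/\OO^{*2}$. We write elements of $\Gamma^r$ as $c=u\varpi^\lambda=(u_i\varpi^{\lambda_i})$, with $u_i\in\OO^*$ and $\lambda\in\mathbb{N}^r$. We set
\[
m(c)=|c|^{-1}\,\frac{\vol\{\kappa\in K,\ d(\kappa)\in c\,T(\OO)^2\}}{\vol\{\kappa\in K,\ d(\kappa)\in T(\OO)^2\}} .
\]

\begin{LM}\label{unram}
Suppose that $\chi$ is unramified, that $f=1$ on $K$, and that $H(F)\cap K$ has volume $1$. Then $J(f,c)=\sum_{c'}m(c')\chi(c')$, where $c'$ runs over the elements of $\Gamma^r$ congruent to $c$ modulo $T(F)^2$.
\end{LM}

\begin{proof}
By Lemma \ref{measure}, this holds up to a constant. The constant is the volume of the set of $h\in H(F)$ such that $Bh=B\kappa$ with $\kappa\in K$ and $d(\kappa)\in T(\OO)^2$. Since $d(h)=1$, this set is $H(F)\cap N(F)K$. If $h=n\kappa$ lies in it, then $\tau(\kappa)=\theta(n)^{-1}n$ is an element of $K$ with principal minors equal to $1$. It thus lies in $\bar N(\OO)N(\OO)$, so $n\in K$. Hence the set is $H(F)\cap K$.
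\end{proof}

We now recall the Chinta--Gunnells function. Let $\x=(x_1,\dots,x_r)$. For a positive root $\alpha=\sum n_i\alpha_i$, put $\x^\alpha=\prod x_i^{n_i}$ and $\htt\alpha=\sum n_i$. We set
\[
D(\x)=\prod_{\alpha>0}\left(1-q^{\htt\alpha-1}\x^{2\alpha}\right).
\]
Let $\sigma_i$ be the substitution which sends $x_i$ to $1/(qx_i)$, sends $x_j$ to $\sqrt q\,x_ix_j$ for $j\sim i$, and fixes the other variables. It permutes the monomials $q^{\htt\alpha}\x^{2\alpha}$ with $\alpha>0$ and $\alpha\neq\alpha_i$. So $D=(1-x_i^2)D_i$, where $D_i$ is invariant under $\sigma_i$. For a function $\phi$, let $\phi_i^+$ and $\phi_i^-$ be its even and odd parts under the simultaneous change of sign of the $x_j$ with $j\sim i$.

\begin{thm}[\cite{CG}; for the polynomiality see \cite{CFG}, \cite{CG2}]\label{CGthm}
There is a rational function $\phi$ such that $\phi(0)=1$, $D\phi$ is a polynomial, and for every $i$
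\[
\phi(\x)=\frac{1-(qx_i)^{-1}}{1-x_i}\,\phi_i^+(\sigma_i\x)+\frac{1}{\sqrt q\,x_i}\,\phi_i^-(\sigma_i\x).
\]
\end{thm}

We write $\phi=\sum_{\mu\in\mathbb{N}^r}a(\mu;q)\x^\mu$ for the function constructed there, and usually omit $q$.

For an integer $n$, put $[n]=1$ if $n$ is even and $[n]=0$ if $n$ is odd. For an even integer $L$, let $\mathcal{S}_L$ be the space of polynomials $R$ such that
\[
R(x)=(qx^2)^{L/2}R(1/(qx)).
\]
This space is stable under $x\mapsto-x$, and $\mathcal{S}_L\mathcal{S}_{L'}\subset\mathcal{S}_{L+L'}$. A nonzero element of $\mathcal{S}_L$ vanishes at $0$ to order at most $L/2$. In particular $\mathcal{S}_{-2}=0$.

Fix $i$, and fix the $\mu_j$ for $j\neq i$. Put $n_\mu=\sum_{j\sim i}\mu_j$ and $T_\mu(x)=\sum_{\mu_i}a(\mu)x^{\mu_i}$. Then
\begin{equation}\label{fibre}
(1-x)^{[n_\mu]}\,T_\mu(x)\in\mathcal{S}_{n_\mu-1+[n_\mu]} .
\end{equation}
Indeed, expanding the identity of Theorem \ref{CGthm} in the variables $x_j$ with $j\neq i$ gives the required functional equation. As $D\phi$ is a polynomial, the left side of (\ref{fibre}) can have finite poles only at $\pm1$. The functional equation excludes these, since there is no pole at $\pm1/q$.

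For $u\in(\OO^*)^r$ and $\mu,\nu\in\mathbb{N}^r$, we define a sign
\[
\epsilon(u,\mu,\nu)=\prod_{i\in I_1}\eta(\delta_i)^{\mu_i}\prod_{l\in I_2}\eta(\delta_l)^{\nu_l}\prod_{\text{edges }(i,l)}\eta(u_l)^{\mu_i}\,\eta\big((-1)^{\mu_i+\nu_i}u_i\big)^{\nu_l}.
\]

\begin{thm}\label{local}
For every $u\in(\OO^*)^r$, one has the identity of power series
\[
\sum_{\lambda}m(u\varpi^\lambda)\,\x^\lambda=D(\x)\sum_{\mu,\nu}\epsilon(u,\mu,\nu)\,a(\mu)\,a(\nu)\,\x^{\mu+\nu}.
\]
\end{thm}

\begin{proof}
We show that both sides satisfy one system of functional equations, which determines a solution from its constant terms.

Let $m'$ be any function on $\Gamma^r$. Choose $i\in I$, an element $\hat c=(c_j)_{j\neq i}$ of $\Gamma^{r-1}$, and $e\in\{0,1\}$. Put
\[
M_{\hat c,e}[m'](x)=\sum_{c_i=u_i\varpi^{\lambda_i}\in\Gamma}m'(c)\,\eta(u_i)^e\,x^{\lambda_i}.
\]
To $\Delta=\delta_i\prod_{j\sim i}c_j$ and $e$ we attach
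\begin{equation}\label{data}
\begin{gathered}
n=v(\Delta),\qquad z=\eta\big((-1)^n\Delta\varpi^{-n}\big),\\
P(x)=(1-x)^{[e]}(1-zx)^{[n-e]},\qquad L=n-2+[e]+[n-e].
\end{gathered}
\end{equation}
The integer $L$ is even, and $L\le n$. We call $m'$ \emph{balanced} if, for all choices of $i$, $\hat c$ and $e$,
\[
\frac{P(x)}{1-x^2}\,M_{\hat c,e}[m'](x)\in\mathcal{S}_L .
\]

\medskip\noindent\textbf{Step 1.} \emph{The function $m$ is balanced, and $m(u)=1$ for $u\in(\OO^*)^r$.}

Let $K(\hat c)$ be the set of $\kappa\in K$ such that $d_j(\kappa)\in c_j\OO^{*2}$ for all $j\neq i$. By Lemma \ref{rankone}, it is stable under left translation by $G_i(\OO)$. When $a$ runs over $G_i(\OO)$, the vector $a^{-1}v_i$ is uniformly distributed among the primitive vectors of $W_i$. Averaging over $a$, we see that $M_{\hat c,e}[m]$ is a constant multiple of
\[
\int_{K(\hat c)}Z_{y_{i,\kappa},e}(x)\,d\kappa ,
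\]
where $Z_{y,e}$ is the series defined in the appendix. For $\kappa\in K(\hat c)$, the form $y_{i,\kappa}$ is integral, and its discriminant lies in $\Delta\OO^{*2}$. So $m$ is balanced by Proposition \ref{binary}.

Now take $\hat c$ made of units, and $e=1$. Then $L=-2$, so $M_{\hat c,1}[m]=0$. Its constant term shows that $m(u)$ does not depend on $u_i$. This holds for every $i$, and $m(1)=1$.

\medskip\noindent\textbf{Step 2.} \emph{The right hand side is balanced.}

Let $m_0$ be the function on $\Gamma^r$ whose generating series is the double sum in the theorem, without the factor $D$. We first show that
\begin{equation}\label{m0}
P\cdot M_{\hat c,e}[m_0]\in\mathcal{S}_L .
\end{equation}
It is enough to treat the contribution of a fixed decomposition $\lambda_j=\mu_j+\nu_j$ for $j\neq i$. Then $n=n_\mu+n_\nu$. Put $w=\delta_i\prod_{j\sim i}u_j$, so that $z=\eta(w)\eta(-1)^n$.

Suppose that $i\in I_2$. As a function of $(u_i,\mu_i,\nu_i)$, the sign $\epsilon$ is a constant times $\eta(u_i)^{n_\mu}z^{\nu_i}$. The sum over $u_i$ vanishes unless $n_\mu\equiv e \pmod 2$. In that case the contribution is $\pm2\,T_\mu(x)T_\nu(zx)$.

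Suppose that $i\in I_1$. Then $\epsilon$ is a constant times $\eta(u_i)^{n_\nu}z_1^{\nu_i}z_2^{\mu_i}$, where $z_1=\eta(-1)^{n_\nu}$ and $z_2=\eta(w)\eta(-1)^{n_\nu}$. The sum over $u_i$ vanishes unless $n_\nu\equiv e\pmod 2$. In that case the contribution is $\pm2\,T_\nu(z_1x)T_\mu(z_2x)$. Notice that $z_1=1$ if $n_\nu$ is even, and that $z_2=z$ if $n_\mu$ is even.

In both cases, by (\ref{fibre}) and the stability of the spaces $\mathcal{S}$ under $x\mapsto-x$, the product of $P$ with the contribution lies in
\[
\mathcal{S}_{n_\mu-1+[n_\mu]}\cdot\mathcal{S}_{n_\nu-1+[n_\nu]}\subset\mathcal{S}_L .
\]
This proves (\ref{m0}).

Now write $D_i=\sum_\gamma p_\gamma(x_i)\prod_{j\neq i}x_j^{2\gamma_j}$. The invariance of $D_i$ under $\sigma_i$ says that $p_\gamma\in\mathcal{S}_{2n_\gamma}$, where $n_\gamma=\sum_{j\sim i}\gamma_j$. Let $m_1$ be the function on $\Gamma^r$ defined by the whole right hand side. Then
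\[
\frac{M_{\hat c,e}[m_1](x)}{1-x^2}=\sum_\gamma p_\gamma(x)\,M_{\hat c\varpi^{-2\gamma},e}[m_0](x),
\]
where we keep the $\gamma$ for which $\hat c\varpi^{-2\gamma}$ is integral. Replacing $\hat c$ by $\hat c\varpi^{-2\gamma}$ does not change $P$, and it lowers $L$ by $2n_\gamma$. So $m_1$ is balanced by (\ref{m0}). Clearly $m_1(u)=1$ for $u\in(\OO^*)^r$.

\medskip\noindent\textbf{Step 3.} \emph{The two functions are equal.}

The difference $m'=m-m_1$ is balanced, and it vanishes on $(\OO^*)^r$. Suppose it is not zero. Choose $c=u\varpi^\lambda$ with $m'(c)\neq0$ and $\sum_j\lambda_j$ minimal. For each $i$, at least one of the two series $M_{\hat c,e}[m']$ has order exactly $\lambda_i$ at $0$. Since $P/(1-x^2)$ is an invertible power series, we obtain
\[
2\lambda_i\leq L\leq n=\sum_{j\sim i}\lambda_j\qquad\text{for all }i .
\]
Multiplying by $\lambda_i\geq0$ and summing, we find that the quadratic form of the Cartan matrix is non-positive at $\lambda$. This form is positive definite, so $\lambda=0$, a contradiction.
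\end{proof}

Summing over $u$ gives a factorization of Hironaka's spherical function at the base point. Let $\phi_1$ be obtained from $\phi$ by keeping the monomials $\x^\mu$ with $\sum_{j\sim l}\mu_j$ even for all $l\in I_2$, and then replacing $x_i$ by $\eta(\delta_i)x_i$ for $i\in I_1$. Define $\phi_2$ in the same way, with $I_1$ and $I_2$ exchanged.

\begin{cor}
With $x_i=q^{-s_i}$ and $\mathrm{Re}\,s_i\geq 1$, one has
\[
\int_K\prod_i|d_i(\kappa)|^{s_i-1}d\kappa=\vol\{\kappa\in K,\ d(\kappa)\in T(\OO)\}\cdot D(\x)\,\phi_1(\x)\,\phi_2(\x).
\]
\end{cor}

\begin{proof}
The sum of $\epsilon(u,\mu,\nu)$ over $u$ imposes the parity conditions defining $\phi_1$ on $\mu$, and those defining $\phi_2$ on $\nu$. When they hold, the powers of $\eta(-1)$ cancel.
\end{proof}

For example, in type $A_2$ one has $\phi=(1-x_1x_2)/\big((1-x_1)(1-x_2)(1-qx_1^2x_2^2)\big)$, and
\[
D\phi_1\phi_2=\frac{(1-x_1^2x_2)(1-x_1x_2^2)}{(1-x_1)(1-x_2)(1-qx_1^2x_2^2)} .
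\]
At $x_1=x_2=1/q$ this equals $(q^2+q+1)/(q^2-q)$. As it should be, this is the number of flags in $\mathbb{F}_q^3$ divided by the number of non-degenerate ones.

\section{Periods of Eisenstein series}

From now on $k$ is a number field, and $\chi=(\chi_i)$ is a character of $T(k)\bs T(\A)$ whose real parts are large. Let $f=\otimes f_v$ with $f_v\in I(\chi_v)$, and let $E(g,f)=\sum_{\gamma\in B(k)\bs G(k)}f(\gamma g)$. We set
\[
\mathcal{P}(f)=\int_{H(k)\bs H(\A)}\ \sum_{\gamma\in B(k)\bs G^\circ(k)}f(\gamma h)\,dh ,
\]
where $dh=\prod dh_v$. If $H$ is anisotropic, then $G^\circ(k)=G(k)$ by Lemma \ref{orbits}, and $\mathcal{P}(f)$ is the period of $E(\cdot,f)$ over $H$.

Nothing is lost by inducing from a square $\chi^2$. Indeed, the unfolding below shows that the period vanishes unless the inducing character is trivial on $T[2](\A)$. Such a character is the square of a character of $T(k)\bs T(\A)$, because an element of $k$ which is everywhere a local square is a square.

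Let $S$ be a finite set of places containing the archimedean and dyadic ones. We take it so large that the ring $\OO_S$ of $S$-integers is principal, and that for $v\notin S$ the $\delta_i$ are units and the hypotheses of Lemma \ref{unram} hold. Put $k_S=\prod_{v\in S}k_v$. Let $(\ ,\ )_S$ be the product of the quadratic Hilbert symbols at the places of $S$, and let $J_S(f,c)=\prod_{v\in S}J(f_v,c)$.

The group $U=\OO_S^*/\OO_S^{*2}$ embeds in $k_S^*/k_S^{*2}$ by class field theory. We fix a complement $\Lambda$ of it. For each prime ideal of $\OO_S$ we choose a generator $p$ whose class lies in $\Lambda$, and we use $p$ as uniformizer. Let $\mathcal{C}$ be the monoid generated by these elements. For $x\in k^*$ and $b\in\mathcal{C}$, put
\[
\leg{x}{b}=\prod_p\eta_p\big(xp^{-v_p(x)}\big)^{v_p(b)} .
\]
This symbol is multiplicative in both variables. For coprime arguments it is the quadratic residue symbol, normalized as in \cite{FF}. For $b\in\mathcal{C}^r$ and $\xi\in\Lambda^r$, we define
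\[
A(b)=\prod_pa(v_p(b);q_p)\prod_{\text{edges }(i,l)}\leg{b_l}{b_i},\qquad
Z_\xi(\chi)=\sum_{b\in\mathcal{C}^r\text{ of class }\xi}A(b)\,\chi^S(b),
\]
where $\chi^S=\prod_{v\notin S}\chi_v$. These are the multiple Dirichlet series of \cite{CG}, split into ray classes. They converge absolutely when the real parts are large, and they continue meromorphically under twisting of $\chi$ by $|\cdot|^s$, $s\in\mathbb{C}^r$. With $\chi^\alpha=\prod\chi_i^{n_i}$ for $\alpha=\sum n_i\alpha_i$, we put
\[
W^S(\chi)=\prod_pD\big(\chi_{1,p}(p),\dots,\chi_{r,p}(p)\big)=\prod_{\alpha>0}L^S(1-\htt\alpha,\chi^{2\alpha})^{-1}.
\]
Finally, for $\varepsilon\in U^r$ and $\xi,\xi'\in\Lambda^r$, let
\[
\Omega(\varepsilon,\xi,\xi')=\prod_{i\in I_1}(\delta_i,\xi_i)_S\prod_{l\in I_2}(\delta_l,\xi'_l)_S\prod_{\text{edges }(i,l)}(\varepsilon_l,\xi_i)_S\,(\varepsilon_i\xi_i\xi_i',\xi'_l)_S .
\]

\begin{thm}\label{global}
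When the real parts of the $\chi_i$ are large, $\mathcal{P}(f)$ converges absolutely, and
\[
\mathcal{P}(f)=W^S(\chi)\sum_{\xi,\xi'\in\Lambda^r}C(\xi,\xi')\,Z_\xi(\chi)\,Z_{\xi'}(\chi),
\]
where
\[
C(\xi,\xi')=2^{-r}\sum_{\varepsilon\in U^r}\Omega(\varepsilon,\xi,\xi')\,J_S(f,\varepsilon\xi\xi').
\]
\end{thm}

\begin{proof}
We compute formally, and justify the convergence at the end.

\medskip\noindent\textbf{Step 1.} \emph{Unfolding.}

By Lemma \ref{orbits}, and because $\chi$ is trivial on $T(k)$,
\begin{equation}\label{unfold}
\mathcal{P}(f)=2^{-r}\sum_c\int_{H(\A)}f(g_ch)\,dh=2^{-r}\sum_c\prod_vJ(f_v,c).
\end{equation}
Here $c$ runs over the classes in $T(k)/T(k)^2$ for which the $H$-torsor $\tau^{-1}(c)$ has a rational point.

Torsors under $H$ satisfy the Hasse principle. For $r=1$ this is the Hasse norm theorem. For $r>1$, the group $H$ is semisimple with fundamental group $\mu_2$. By \cite{San}, Th\'eor\`eme 4.3, the everywhere locally trivial torsors then correspond to the everywhere locally trivial classes in $H^2(k,\mu_2)$, and only the zero class has this property. So for any other $c$, one of the factors $J(f_v,c)$ is zero by definition. We may therefore let $c$ run over all of $T(k)/T(k)^2$ in (\ref{unfold}).

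We now expand the factors outside $S$ by Lemma \ref{unram}. A term of the expansion consists of a class $c$ and a family of elements $c_v'\in\Gamma_v^r$ congruent to $c$, almost all of them units. Since $\OO_S$ is principal, such a term comes from a unique element of
\[
\big((\OO_S-\{0\})/\OO_S^{*2}\big)^r=U^r\times\mathcal{C}^r .
\]
Hence
\begin{equation}\label{dirichlet}
\mathcal{P}(f)=2^{-r}\sum_{c\in U^r\times\mathcal{C}^r}J_S(f,c)\,\chi^S(c)\prod_pm_p(c).
\end{equation}

\medskip\noindent\textbf{Step 2.} \emph{Separation of the two series.}

Insert Theorem \ref{local} at each $p$. The sum becomes a sum over factorizations $c=\varepsilon\,t^2bb'$, with $\varepsilon\in U^r$ and $t,b,b'\in\mathcal{C}^r$. Here $t^2$ records the monomials taken from $D$, while $\mu=v_p(b)$ and $\nu=v_p(b')$. Neither $J_S$ nor the signs depend on $t$. So the sum over $t$ factors out and gives $W^S(\chi)$.

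It remains to compute the product over $p$ of the signs $\epsilon$ for $c=\varepsilon bb'$. At $p$ we have $u_j=c_jp^{-v_p(c_j)}$. For an $S$-unit $x$, the product formula for Hilbert symbols gives $\leg{x}{b}=(x,b)_S$. So the factors involving the $\delta_j$ contribute
\[
\prod_{i\in I_1}(\delta_i,b_i)_S\prod_{l\in I_2}(\delta_l,b_l')_S .
\]
Fix an edge $(i,l)$. The factors $\eta_p(u_l)^{\mu_i}$ contribute
\[
\leg{c_l}{b_i}=(\varepsilon_l,b_i)_S\leg{b_l}{b_i}\leg{b'_l}{b_i}.
\]
The formula for the tame symbol reads
\[
(c_i,b_l')_p=\eta_p\big((-1)^{\mu_i+\nu_i}u_i\big)^{\nu_l}\ \eta_p\big(b'_lp^{-\nu_l}\big)^{\mu_i+\nu_i}.
\]
By the product formula, the factors $\eta_p((-1)^{\mu_i+\nu_i}u_i)^{\nu_l}$ therefore contribute
\[
(c_i,b_l')_S\leg{b_l'}{b_i}\leg{b_l'}{b_i'}.
\]
The symbol $\leg{b_l'}{b_i}$, which is the only residue symbol coupling $b$ with $b'$, occurs twice and cancels. If $\xi$ and $\xi'$ are the classes of $b$ and $b'$, the total sign is thus
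\[
\Omega(\varepsilon,\xi,\xi')\prod_{\text{edges }(i,l)}\leg{b_l}{b_i}\leg{b_l'}{b_i'}.
\]
As $\chi^S(\varepsilon)=1$, the equality (\ref{dirichlet}) becomes
\[
\mathcal{P}(f)=2^{-r}W^S(\chi)\sum_{\varepsilon,b,b'}J_S(f,\varepsilon\xi\xi')\,\Omega(\varepsilon,\xi,\xi')\,A(b)\chi^S(b)\,A(b')\chi^S(b').
\]
This is the stated formula.

\medskip\noindent\textbf{Step 3.} \emph{Convergence.}

For $|f|$ and $|\chi|$, all terms in Step 1 are non-negative, so (\ref{dirichlet}) holds in $[0,\infty]$. The integrals $J_S$ are finite by Lemma \ref{measure}, and they take finitely many values. The right side of (\ref{dirichlet}) is then bounded by the sum of absolute values over $(\varepsilon,t,b,b')$. This sum converges when the real parts are large, which justifies all the preceding steps.
\end{proof}

When $H$ is anisotropic, the identity extends to all values of the parameters by meromorphic continuation. Here is its classical form. For a positive definite lattice $\mathcal{L}$ of rank $n$, put
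\[
\zeta(\mathcal{L},s)=\sum_{\mathcal{L}_1\subset\dots\subset\mathcal{L}_{n-1}\subset\mathcal{L}}\ \prod_{i=1}^{n-1}\det(\mathcal{L}_i)^{-s_i},
\]
where the sum is over flags of primitive sublattices with $\mathcal{L}_i$ of rank $i$. Choose an orthogonal basis of $\mathcal{L}\otimes\mathbb{Q}$. Choose $S$ containing $2$ and $\infty$, such that for $p\notin S$ the lattice $\mathcal{L}_p$ is unimodular and spanned by this basis. Write $Z_\xi(s)$ for the series of type $A_{n-1}$ over $\mathbb{Q}$ with $\chi_i=|\cdot|^{s_i}$.

\begin{cor}
There are rational functions $R_{\xi,\xi'}$ of the $p^{-s_i}$, for the primes $p\in S$, such that
\[
\sum_{\mathcal{L}'}\frac{\zeta(\mathcal{L}',s)}{|\mathrm{Aut}\,\mathcal{L}'|}
=\frac{\sum_{\xi,\xi'}R_{\xi,\xi'}(s)\,Z_\xi(s)\,Z_{\xi'}(s)}{\prod_{1\leq i\leq j\leq n-1}\zeta^S(2s_i+\dots+2s_j-j+i)} ,
\]
where $\mathcal{L}'$ runs over the classes in the genus of $\mathcal{L}$.
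\end{cor}

\begin{proof}
Take $G=SL(n)$ and $f(g)=\prod_i\|g^{-1}v_i\|^{-2s_i}$. Here $\|\cdot\|$ is the adelic height on $V_i=\wedge^i\mathbb{Q}^n$ given by the lattice $\wedge^i\mathcal{L}$ and its Euclidean norm. Then $E(h,f)=\zeta(h\mathcal{L},s)$ for $h\in H(\A)$. So $\mathcal{P}(f)$ is a constant multiple of the left hand side. The factor $J(f_\infty,c)$ is a constant times a monomial in the $p^{-s_i}$, $p\in S$, if all $c_i$ are positive, and it is zero otherwise. The other factors of $J_S$ are rational by Proposition \ref{rat}.
\end{proof}

\section{Appendix}

We keep the notations of Section 3, and prove the statement on binary forms used there. Let $y$ be a non-degenerate binary quadratic form over $\OO$, and let $e\in\{0,1\}$. We set
\[
Z_{y,e}(x)=\int_{\mathbb{P}^1(\OO)}(qx)^{v(y(w))}\,\eta\big(y(w)\varpi^{-v(y(w))}\big)^e\,dw .
\]
Here $w$ is a primitive vector, and each residue disc has measure $1/q$. The following is an elementary form of the functional equation in size two (compare \cite{Hi}).

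\begin{prop}\label{binary}
Let $\Delta$ be the discriminant of $y$, and let $n,z,P,L$ be attached to $\Delta$ and $e$ by (\ref{data}). Then $R=P\,Z_{y,e}/(1-x^2)$ belongs to $\mathcal{S}_L$.
\end{prop}

\begin{proof}
As $q$ is odd, $y$ is equivalent over $\OO$ to $t(w_1^2-\Delta_0w_2^2)$, with $t$ and $\Delta_0$ in $\OO$. The factor $t$ multiplies $Z_{y,e}$ by $\pm(qx)^{v(t)}$, which lies in $\mathcal{S}_{2v(t)}$. It does not change $P$, and it increases $L$ by $2v(t)$. So we may assume that $y=w_1^2-\Delta w_2^2$. We write $Z_\Delta$ and $R_\Delta$ for the corresponding series.

Suppose that $n=0$. The reduction of $y$ has $1+z$ zeros on $\mathbb{P}^1(\mathbb{F}_q)$. They are simple, and on each of the corresponding discs $y$ is a coordinate with image $\varpi\OO$. At the other $q-z$ points, $y$ takes square and non-square values equally often. So $Z_\Delta=0$ if $e=1$. If $e=0$, then
\[
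Z_\Delta=1-\frac zq+(1+z)\Big(1-\frac1q\Big)\frac{x}{1-x},\qquad R_\Delta=1-\frac zq .
\]

Suppose that $n\geq1$. The points with $w_1$ a unit contribute $1$, and the other points are the $(w_1,1)$ with $w_1\in\varpi\OO$. If $n=1$, we get $Z_\Delta=1+z^ex$. Since $P=1-z^ex$, this gives $R_\Delta=1$. If $n\geq2$, we substitute $w_1=\varpi w_1'$. In $Z_{\Delta\varpi^{-2}}$, the points $(1,w_2)$ with $w_2\in\varpi\OO$ contribute $1/q$. We thus obtain
\[
Z_\Delta=1+qx^2\big(Z_{\Delta\varpi^{-2}}-q^{-1}\big),\qquad\text{that is,}\qquad R_\Delta=P+qx^2R_{\Delta\varpi^{-2}} .
\]

Hence $R_\Delta$ is always a polynomial. We claim that
\[
(1-qx^2)R_\Delta(x)=P(x)-(qx^2)^{L/2+1}P(1/(qx)).
\]
For $n=0$ and $n=1$ this is checked from the values above, and the general case follows from the recursion. Substituting $1/(qx)$ for $x$ in this identity gives $R_\Delta(x)=(qx^2)^{L/2}R_\Delta(1/(qx))$.
\end{proof}

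\end{document}
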